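\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}

\begin{document}

\title[Fiber functors on twisted categories]{Unitary fiber functors on twisted representation categories of compact Lie groups}
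\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact Lie group and $\Phi$ a $3$-cocycle on the dual of a finite central subgroup. We describe all unitary fiber functors on the twisted category $\Rep(G)^\Phi$, and we give a necessary and sufficient condition for their existence in terms of finite subgroups. The main step is to prove that a compact group with a full multiplicity ergodic action on a factor has abelian identity component. For $G=\SU(2)^3$ every cocycle turns out to be realized by a compact quantum group, contrary to a conjecture of Neshveyev and Yamashita, while for $G=\SU(2)^m$ with large $m$ almost none is. For $G=\SU(n)$ we get a description of the Kac type quantum groups with the fusion rules of $G$.
\end{abstract}

\maketitle

\section*{Introduction}

Woronowicz~\cite{Wor} asked for a classification of the compact quantum groups whose representations have the same fusion rules and dimensions as those of $\SU(n)$. By the work of Kazhdan and Wenzl~\cite{KW,Jor}, the representation category of such a quantum group has the form $\Rep(\SU_q(n))^\Phi$, where $q>0$ and the associativity morphisms are modified by a $3$-cocycle $\Phi$ on the dual of the center. What remains is to find the unitary fiber functors on these categories, and this question makes sense for $\Rep(G_q)^\Phi$ for every simply connected semisimple compact Lie group~$G$. Neshveyev and Yamashita~\cite{NY1} constructed such a functor whenever $\Phi$ becomes a coboundary on the weight lattice $P$. They left the other cocycles as an open problem, and conjectured that for them $\Rep(G)^\Phi$ has no unitary fiber functors.

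For $q\ne1$ the dimension-preserving unitary fiber functors are now understood. By results of Neshveyev and Yamashita~\cite{NY2} and of Bichon, Neshveyev and Yamashita~\cite{BNY}, they all factor through the maximal torus, so they exist only for the cocycles treated in~\cite{NY1}. The proof recovers the torus as the maximal Kac quantum subgroup of $G_q$ and says nothing about $q=1$. That case is singled out in the survey~\cite{NY3} as one of the main open questions.

The difficulty at $q=1$ is present already for trivial $\Phi$. Landstad~\cite{La} and Wassermann~\cite{Wa1} showed that unitary fiber functors on $\Rep(G)$ correspond to ergodic actions of full multiplicity, and that each of these is induced from an action of a closed subgroup on a factor. Finite groups with such actions are described by nondegenerate $2$-cocycles, see also~\cite{Mov}. For infinite groups, Wassermann~\cite{Wa2} handled $\SU(2)\times\SU(2)$ and $\SU(3)$, and Neshveyev and Tuset~\cite[Section~1]{NT} asked whether a connected group with such an action must be abelian. The corresponding algebraic question is due to Etingof and Gelaki~\cite[Question~7.2]{EG}. Gelaki~\cite{Gel} has recently answered it for cocycles lying in a regular family through the trivial one, and has classified the fiber functors for reductive groups whose identity component is a torus.

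Our principal result, Theorem~\ref{thm:abelian}, is that \emph{a compact group with a full multiplicity ergodic action on a factor has abelian identity component}. The idea is as follows. The factor decomposes over the conjugacy classes of $G$, and the multiplicities in this decomposition obey a reciprocity law that exchanges conjugacy classes and representations. On the maximal torus the law produces a positive measure with integer Fourier coefficients, one of whose marginals is given by the Weyl density. Cohen's idempotent theorem then forces this density to be constant, so there are no roots.

From this we deduce that \emph{every unitary fiber functor on $\Rep(G)^\Phi$ is induced from a subgroup with abelian identity component} (Theorem~\ref{thm:induced}). Such functors are given by ordinary group cochains (Proposition~\ref{prop:data}). We then show that \emph{a unitary fiber functor exists if and only if there is one induced from a finite subgroup}, and turn this into a cohomological criterion (Theorem~\ref{thm:existence}). The criterion differs from the conjectured one. For $\SU(2)^3$ it holds for all cocycles, as can be seen directly from the graded twisting of~\cite{BNY}. For products of many simple factors it fails for almost all cocycles.

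Together with the results for $q\ne1$, this describes the dimension-preserving unitary fiber functors on $\Rep(G_q)^\Phi$ for all $G$, $q>0$ and $\Phi$. In particular, Woronowicz's problem is reduced to group theory also in the Kac case. We do not classify nonunitary functors, nor the functors that change dimensions, which occur only for $q\ne1$. Ergodic actions of less than full multiplicity are also outside the scope of our method.

\section{Preliminaries}

\subsection{Twisted representation categories}

Let $G$ be a compact group, $Z$ a finite central subgroup, $\Gamma=\hat Z$, and $\Phi\in Z^3(\Gamma;\T)$. All cochains are normalized. Replacing $\Phi$ by a cohomologous cocycle, we assume that its values are roots of unity. A representation has \emph{degree} $a\in\Gamma$ if $Z$ acts on it by the character $a$. In $\Rep(G)^\Phi$ the associativity morphism for objects of degrees $a,b,c$ is the scalar $\Phi(a,b,c)$. Thus a unitary fiber functor consists of a $*$-functor $F$ into finite dimensional Hilbert spaces, with $F(\C)=\C$, and natural unitaries $F_2\colon F(U)\otimes F(V)\to F(U\otimes V)$, trivial if $U$ or $V$ is the unit object, such that
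\begin{equation}\label{eq:fiber}
F_2(\iota\otimes F_2)=\Phi(a,b,c)\,F_2(F_2\otimes\iota)
\end{equation}
on objects of degrees $a,b,c$. Every such functor preserves dimensions. For $\Phi=1$ see \cite[Appendix~A]{NT}, and the general case follows by considering $V\otimes\bar V$, which has degree zero for irreducible $V$.

If $Z\subset H\subset G$ is a closed subgroup, we say that $F$ is \emph{induced from $H$} if it is isomorphic to the composition of the restriction $\Rep(G)^\Phi\to\Rep(H)^\Phi$ with a unitary fiber functor on $\Rep(H)^\Phi$.

The function
$$
\alt(\Phi)(a_1,a_2,a_3)=\prod_{\sigma\in S_3}\Phi(a_{\sigma(1)},a_{\sigma(2)},a_{\sigma(3)})^{\sgn(\sigma)}
$$
is a character in each variable and depends only on the class of $\Phi$. When $G$ is simply connected and semisimple we always take $Z=Z(G)$. Then $\Phi$ lifts to a coboundary on $P$ if and only if $\alt(\Phi)=1$ \cite[Corollary~A.4]{NY1}.

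\subsection{Fiber functors and ergodic actions}\label{sec:galois}

Let $F$ be a unitary fiber functor on the representation category of a compact quantum group. By~\cite{BDRV} there are a unital $*$-algebra $\B$ and unitaries $X_V\in\B\otimes\Hom(F(V),V)$ such that
\begin{equation}\label{eq:X}
(1\otimes\psi)X_U=X_V(1\otimes F(\psi)),\qquad
X_{U\otimes V}(1\otimes F_2)=(X_U)_{12}(X_V)_{13}
\end{equation}
for all morphisms $\psi\colon U\to V$. The matrix entries of the $X_V$, with $V$ running through the irreducible classes, form a basis of $\B$. The adjoints of the entries of $X_V$ are linear combinations of the entries of $X_{\bar V}$. A group $G$ of unitary monoidal automorphisms of the forgetful functor acts on $\B$ by the $*$-automorphisms
$$
(\alpha_g\otimes\iota)(X_V)=(1\otimes V(g)^{-1})X_V.
$$

Now let the category be $\Rep(G)$ for a compact group $G$. Then $\B^G=\C$, and the columns of $X_V$ form a basis of $(\B\otimes V)^G$. The unique invariant state $\tau$ on $\B$ is a faithful trace~\cite{HLS}. The von Neumann algebra generated by $\B$ on $L^2(\B,\tau)$ carries an ergodic action of full multiplicity, and all such actions arise in this way. It is a factor if and only if $\B$ has trivial center, in which case $F$ is called \emph{nondegenerate}. In general, the center of $\B$ is the algebra $\C[G/N]$ of regular functions on a homogeneous space, and $F$ is induced from a nondegenerate functor on $\Rep(N)$. These results of Landstad and Wassermann can be found in \cite[Section~1]{NT}.

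\subsection{Groups with abelian identity component}\label{sec:virt}

Let $H$ be a compact Lie group with an open abelian normal subgroup $S$, and put $E=H/S$. A section $s\colon E\to H$ defines a cocycle $\eps\in Z^2(E;S)$ by $s(x)s(y)=\eps(x,y)s(xy)$. The quotient of $S$ by its torsion is a rational vector space, so $s$ can be chosen such that the values of $\eps$ have finite order. Write $S[k]=\{t\in S\mid t^k=1\}$. Then for all sufficiently divisible $k$ the set
$$
H_k=S[k]\,s(E)
$$
is a finite subgroup. These subgroups form a directed family with dense union in $H$.

\section{Nondegenerate fiber functors}

This section is devoted to the following result.

\begin{thm}\label{thm:abelian}
If a compact group $G$ has a full multiplicity ergodic action on a factor, then its identity component $G^0$ is abelian. Consequently, every unitary fiber functor on the representation category of a compact group is induced from a closed subgroup with abelian identity component.
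\end{thm}

Fix a nondegenerate unitary fiber functor $F$ on $\Rep(G)$, with associated algebra $\B$.

\subsection{Decomposition over conjugacy classes}

Choose orthonormal bases in $V$ and $F(V)$. Denote by $v_{ij}\in\C[G]$ the matrix coefficients of $V$ and by $x_{ia}\in\B$ the entries of $X_V$. Put
$$
\pi(v_{ij})b=\sum_a x_{ia}\,b\,x_{ja}^*\qquad(b\in\B).
$$
In other words, $\pi(v_{ij})b$ is the $(i,j)$-entry of $X_V(b\otimes1)X_V^*$. By~\eqref{eq:X} this defines a unital representation of the algebra $\C[G]$ on $\B$, known in Hopf--Galois theory as the Miyashita--Ulbrich action.

\begin{lem}
The map $\pi$ extends to a $*$-representation of $C(G)$ on $L^2(\B,\tau)$, and $\alpha_g\pi(f)\alpha_g^{-1}=\pi(f(g^{-1}\cdot g))$.
\end{lem}

\begin{proof}
The element $\sum_ix_{ia}x_{ic}^*$ is $G$-invariant, so it equals its trace $\tau(\sum_ix_{ic}^*x_{ia})=\delta_{ac}$. Hence the square matrix $(x_{ia}^*)_{i,a}$ is an isometry. As it lies in a finite von Neumann algebra, it is unitary, that is, $\sum_ax_{ka}^*x_{ja}=\delta_{jk}$. For $b_j\in\B$ we therefore get
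$$
\sum_i\Big\|\sum_j\pi(v_{ij})b_j\Big\|_2^2=\sum_{j,k,a}\tau(x_{ja}b_j^*b_kx_{ka}^*)=\sum_j\|b_j\|_2^2 .
$$
So the operator matrix $(\pi(v_{ij}))_{i,j}$ is isometric. It has the inverse $(\pi(\bar v_{ji}))_{i,j}$, whence $\pi(v_{ij})^*=\pi(\bar v_{ij})$. Every $*$-character of $\C[G]$ is evaluation at a point, so $\pi$ extends to $C(G)$. Covariance follows from the formula for $\alpha_g$.
\end{proof}

For class functions $f$, the operators $\pi(f)$ are normal and commute with each other and with $G$. They preserve the spectral subspaces of $\B$, which are finite dimensional. It follows that
$$
\B=\bigoplus_C\B_C,
$$
where $C$ runs through the conjugacy classes of $G$ and class functions act on $\B_C$ by their values on $C$. Since class functions separate conjugacy classes, the representation of $C(G)$ on the closure of $\B_C$ factors through the restriction to $C$. Define
$$
n_C(\chi_V)=\dim(\B_C\otimes V)^G
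$$
and extend $n_C$ additively to the ring $R(G)$ of virtual characters. For fixed $f\in R(G)$ the integers $n_C(f)$ vanish for all but finitely many $C$.

\begin{lem}\label{lem:reciprocity}
For all $f,h\in R(G)$ we have
$$
\sum_Cf(C)\,n_C(h)=\sum_Ch(C^{-1})\,n_C(f)\qquad\text{and}\qquad n_{\{e\}}(f)=\int_Gf(g)\,dg .
$$
\end{lem}

\begin{proof}
We may assume that $f=\chi_U$ and $h=\chi_V$. The first sum is the trace of $\pi(\chi_U)\otimes1$ on $(\B\otimes V)^G$. The columns of $X_V$ form an orthonormal basis of this space, so the trace equals
$$
\sum_{x,y}\tau(y^*xyx^*),
$$
where $x$ runs through the entries of $X_U$ and $y$ through those of $X_V$. Since $\tau$ is a trace, the complex conjugate of $\tau(y^*xyx^*)$ is $\tau(x^*yxy^*)$. So exchanging $U$ and $V$ conjugates the sum, which is the first identity.

An element $b$ lies in $\B_{\{e\}}$ if and only if $X_V(b\otimes1)X_V^*=b\otimes1$ for all $V$, that is, if and only if $b$ is central. By nondegeneracy $\B_{\{e\}}=\C$, and the second identity follows.
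\end{proof}

\subsection{Restriction to the maximal torus}

Assume that $G$ is a Lie group. Let $T$ be a maximal torus of $G^0$, and consider the finite groups $W=N_G(T)/T$ and $W_0=N_{G^0}(T)/T$. The conjugacy classes of $G$ contained in $G^0$ correspond to the $W$-orbits in $T$. We write $[t]$ for the class of $t\in T$ and $W_t$ for its stabilizer in $W$.

For $\mu\in\hat T$, the function $\sigma_\mu=\sum_{w\in W}w\mu$ is the restriction to $T$ of a unique virtual character of $G^0$, which is invariant under $G$. Inducing it to $G$ we get $f_\mu\in R(G)$ that vanishes outside $G^0$ and equals $[G:G^0]\sigma_\mu$ on $T$. Define a finitely supported function $m_\mu\colon T\to\Z$ by
$$
m_\mu(t)=|W_t|\,n_{[t]}(f_\mu).
$$
Then $\sum_tm_\mu(t)\nu(t)=[G:G^0]^{-1}\sum_Cf_\nu(C)n_C(f_\mu)$ for $\nu\in\hat T$. Hence Lemma~\ref{lem:reciprocity} and the Weyl integration formula give
\begin{equation}\label{eq:m}
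\sum_{t\in T}m_\mu(t)\nu(t)=\sum_{t\in T}m_\nu(t)\overline{\mu(t)},\qquad
m_\nu(e)=|W|^2\int_T\nu(t)J(t)\,dt,
\end{equation}
where $J=|W_0|^{-1}\prod_{\beta>0}|1-\beta|^2$, the product being over the positive roots.

\begin{lem}\label{lem:positive}
There is a nonzero trigonometric polynomial $\delta\ge0$ on $T$ with integer coefficients such that $m_\mu(t)\ge0$ for all $\mu$ whenever $\delta(t)\ne0$.
\end{lem}

\begin{proof}
Take a finite set $\Sigma$ of nontrivial characters of $T$ that contains the roots and, for every $w\in W_0\setminus\{e\}$, a character of the form $w\lambda-\lambda$. Put $\delta=\prod_{\beta\in\Sigma}|1-\beta|^2$. If $\delta(t)\ne0$, then the centralizer of $t$ in $G^0$ is $T$. Therefore $C=[t]$ is a finite union of $G^0$-orbits isomorphic to $G^0/T$.

The closure of $\B_C$ is a covariant representation of $C(C)$ and $G^0$. By the imprimitivity theorem, as a representation of $G^0$ it is isomorphic to $\Ind_T^{G^0}\mathcal E$ for a unitary representation $\mathcal E$ of $T$. For a finite dimensional representation $V$ of $G^0$, Frobenius reciprocity gives
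$$
n_C(\Ind_{G^0}^G\chi_V)=\dim(\B_C\otimes V)^{G^0}=\dim(\mathcal E\otimes V)^T=\sum_{\lambda\in\hat T}\dim V_\lambda\,\dim\mathcal E_{-\lambda}.
$$
In particular, the weight spaces $\mathcal E_\lambda$ are finite dimensional. By additivity we conclude that $n_C(f_\mu)=\sum_{w\in W}\dim\mathcal E_{-w\mu}\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian} for Lie groups]
By~\eqref{eq:m} and Lemma~\ref{lem:positive}, the functions $m_\mu$ satisfy the assumptions of Proposition~\ref{prop:cohen} in the Appendix. Hence $J$ is constant. But $J$ has integral $1$, and it vanishes at $e$ as soon as there is a root. So $G^0=T$. The second statement of the theorem follows from the first by Section~\ref{sec:galois}.
\end{proof}

\subsection{General compact groups}

The remaining case of the theorem is not used in later sections.

\begin{proof}[End of the proof of Theorem~\ref{thm:abelian}]
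Let $K\subset G$ be a closed normal subgroup such that $\bar G=G/K$ is a Lie group. It suffices to show that $\bar G^0$ is abelian.

For a smaller subgroup $K'$ of the same kind, $\B^{K'}$ is the algebra associated with the restriction of $F$ to $\Rep(G/K')$. So its center consists of the regular functions on the quotient of $G/K'$ by a subgroup with abelian identity component. Denote by $A_{K'}$ the $K$-invariant part of this center, which is the commutant of $\B^{K'}$ in $\B^K$. The algebras $A_{K'}$ decrease with $K'$, and their intersection is $\C$. Fixing a point in the spectrum of $A_K$, we can write $A_{K'}=\C[\bar G/N_{K'}]$ for an increasing net of closed subgroups $N_{K'}$. They have abelian identity components, and their union is dense in $\bar G$.

By Jordan's theorem there is $j\ge1$ such that $x^jy^j=y^jx^j$ for all elements $x,y$ of any finite subgroup of $\bar G$. By Section~\ref{sec:virt} this identity holds in every $N_{K'}$, hence in $\bar G$. As every element of $\bar G^0$ is a $j$-th power, $\bar G^0$ is abelian.
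\end{proof}

\section{Fiber functors on twisted categories}

From now on $G$ is a compact Lie group.

\subsection{Reduction to subgroups}

\begin{thm}\label{thm:induced}
Every unitary fiber functor $F$ on $\Rep(G)^\Phi$ is induced from a closed subgroup $Z\subset H\subset G$ with abelian identity component.
\end{thm}

\begin{proof}
In order to work with an associative algebra, we first trivialize $\Phi$. Choose a free group $\FF$ with a surjection $w\mapsto[w]$ onto $\Gamma$. Since $H^3(\FF;\T)=0$, there is a $2$-cochain $c$ on $\FF$ with $\partial c=\Phi^{-1}$. Let $\D$ be the category of finite dimensional $\FF$-graded unitary representations of $G$ whose $w$-component has degree $[w]$, with the usual tensor product and associativity morphisms. It is the representation category of a compact quantum group. For $V$ of degree $[w]$, write $V_w$ for $V$ placed in the $w$-component. Then
$$
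\tilde F(V_w)=F(V),\qquad \tilde F_2=c(w,w')F_2\quad\text{on}\quad\tilde F(U_w)\otimes\tilde F(V_{w'})
$$
is a unitary fiber functor on $\D$. Its algebra is a graded $*$-algebra $\B=\bigoplus_{w\in\FF}\B_w$ with an action of $G$, and $\B_e$ is the algebra associated with the restriction of $F$ to $\Rep(G/Z)$. By Theorem~\ref{thm:abelian}, the center of $\B_e$ is $\C[G/N]$ for a closed subgroup $N\supset Z$ such that $N/Z$, and hence $N$, has abelian identity component.

\smallskip
Given $w\in\FF$, take a nonzero $V$ of degree $[w]$, and let $x_a\in\B_w$ be the entries of one row of $X_{V_w}$, so that $\sum_ax_ax_a^*=1$. For $z$ in the center of $\B_e$ put $\theta_w(z)=\sum_ax_azx_a^*$. Since $x_a^*\B_w\subset\B_e$, we have
$$
\theta_w(z)\,b=b\,z\quad\text{for all }b\in\B_w,
$$
and this property determines $\theta_w(z)$. It follows that $\theta$ is an action of $\FF$ on $\C[G/N]$ by $G$-equivariant $*$-automorphisms. If $[w]=0$, then by~\eqref{eq:X} the unitary $X_{\C_w}\in\B_w$ commutes with $\B_e$, so $\theta_w=\iota$. Thus $\theta$ factors through the finite group $\Gamma$.

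Equivariant automorphisms of $G/N$ are right translations by elements of the normalizer of $N$. Hence the fixed point algebra of $\theta$ is $A=\C[G/H]$ for a subgroup $H$ containing $N$ with finite index. In particular, $H^0=N^0$ is abelian. By construction, $A$ consists of the elements of $\B_e$ that are central in $\B$.

\smallskip
It remains to extend $F$ to $H$-morphisms. For $U,V\in\D$ and a grading-preserving $H$-morphism $\psi\colon U\to V$, define $\tilde\psi\in A\otimes\Hom(U,V)$ by $\tilde\psi(gH)=V(g)\psi U(g)^{-1}$. The entries of $X_V^*\tilde\psi X_U$ are $G$-invariant elements of $\B_e$, hence scalars. We thus get an operator
\begin{equation}\label{eq:extension}
F'(\psi)=X_V^*\tilde\psi X_U\colon\tilde F(U)\to\tilde F(V).
\end{equation}
The map $F'$ respects compositions and adjoints, and by~\eqref{eq:X} it agrees with $\tilde F$ on $G$-morphisms. From~\eqref{eq:X} and the centrality of $A$ we also get
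$$
F'(\psi\otimes\psi')\tilde F_2=\tilde F_2\,(F'(\psi)\otimes F'(\psi')).
$$
Apply this with $\psi$ the identity of $\C_u$, where $[u]=0$, so that $\tilde F_2$ is a scalar. We see that for an $H$-morphism $U\to V$ between representations of degree $a$, the value of $F'$ on $U_w\to V_w$ is the same for all $w$ with $[w]=a$. Therefore $F'$ and $F_2$ define a unitary tensor functor on the full subcategory of $\Rep(H)^\Phi$ formed by restrictions of representations of $G$. Every representation of $H$ is a direct summand of such a restriction, so this functor extends to $\Rep(H)^\Phi$.
\end{proof}

\begin{remk}
The pair $(H,F')$ just constructed is canonical up to conjugacy. Indeed, suppose $F$ is induced from a functor $F_1$ on $\Rep(H_1)^\Phi$, with algebra $\B_1$ and unitaries $X_V^1$ built as above. Then $X_V\mapsto(g\mapsto V(g)X_V^1)$ identifies $\B$ with $\Ind_{H_1}^G\B_1$, so $\C[G/H_1]\subset A$. Hence $H_1$ contains a conjugate of $H$. If $H_1=H$, then~\eqref{eq:extension} returns $F_1$, up to the choice of a base point in the spectrum of $A$, that is, up to the normalizer of $H$.
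\end{remk}

\subsection{Cohomological data}

Let $H\supset Z$ be a compact Lie group in which $Z$ is central, and let $S\supset Z$ be an open abelian normal subgroup. If $H^0$ is abelian, we can take $S=H^0Z$. With $E$, $s$ and $\eps$ as in Section~\ref{sec:virt}, consider the discrete group $\Pi=\hat S\rtimes E$ and the $3$-cocycle
\begin{equation}\label{eq:omega}
\omega\big((\lambda_1,x_1),(\lambda_2,x_2),(\lambda_3,x_3)\big)=\Phi(\lambda_1,\lambda_2,\lambda_3)\,\langle x_1x_2\lambda_3,\eps(x_1,x_2)\rangle^{-1}
\end{equation}
on it, where $\Phi$ is pulled back along the restriction map $\hat S\to\Gamma$. Note that $\omega$ is trivial on $E$. A $2$-cocycle on a finite group is called nondegenerate if its twisted group algebra is simple.

\begin{defn}
A pair $(L,\varphi)$ is \emph{admissible} if $L\subset\Pi$ is a subgroup with $EL=\Pi$, and $\varphi$ is a $\T$-valued $2$-cochain on $L$ such that $\partial\varphi=\omega|_L$ and the cocycle $\varphi|_{E\cap L}$ is nondegenerate.
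\end{defn}

For finite $H$ the next statement is a case of Ostrik's description of fiber functors on group-theoretical categories~\cite{Ost}. For $\Phi=1$ an equivalent parametrization is given by Gelaki~\cite{Gel}. The same argument works in general.

\begin{prop}\label{prop:data}
Every admissible pair defines a unitary fiber functor on $\Rep(H)^\Phi$, and up to isomorphism all unitary fiber functors are obtained in this way.
\end{prop}

\begin{proof}
Put $\V=\Rep(S)^\Phi$. For $x\in E$, let $\beta^x$ be the strict autoequivalence of $\V$ given by composition with $t\mapsto s(x)^{-1}ts(x)$. Let $\beta^x\beta^y(V)\to\beta^{xy}(V)$ be the action of $\eps(x,y)$ on $\beta^{xy}(V)$. This is a unitary action of $E$ on $\V$. For a representation $V$ of $H$, the operators $V(s(x))\colon\beta^x(V)\to V$ form an equivariant structure on $V|_S$, and this identifies $\Rep(H)^\Phi$ with the equivariantization $\V^E$. The crossed product $\V\rtimes E$ is the category of $\Pi$-graded Hilbert spaces with associator~\eqref{eq:omega}; see \cite[Section~1.2]{BNY} for the general formula.

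By Tambara's theorem~\cite{Tam}, for a finite group $E$ the assignment $\M\mapsto\M^E$ is a one-to-one correspondence between module categories over $\V\rtimes E$ and over $\V^E$. Its inverse takes modules over the algebra $C(H/S)\in\V^E$, cf.~\cite[Section~2]{Gel}. Both operations amount to taking modules over a separable C$^*$-Frobenius algebra. So they restrict to indecomposable semisimple module C$^*$-categories with finitely many simple objects.

In such a module category $\M$ over $\V\rtimes E$, the group $\Pi$ permutes the simple objects transitively. If $L$ is the stabilizer of a simple object $M$, then a choice of unitaries $l\otimes M\cong M$, $l\in L$, gives a cochain $\varphi$ with $\partial\varphi=\omega|_L$. The pair $(L,\varphi)$ determines $\M$, and every such pair with $L$ of finite index occurs. The simple objects of $\M^E$ correspond to an $E$-orbit in $\Pi/L$ together with an irreducible projective representation of its stabilizer. For the orbit of $M$ the stabilizer is $E\cap L$ and the cocycle is $\varphi|_{E\cap L}$, up to inversion. Hence $\M^E$ has exactly one simple object if and only if $(L,\varphi)$ is admissible. Finally, module C$^*$-categories with one simple object are the same as unitary fiber functors.
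\end{proof}

Let $G$ be simply connected and semisimple, with maximal torus $T$. For $q\ne1$, every dimension-preserving unitary fiber functor on $\Rep(G_q)^\Phi$ factors through $\Rep(T)^\Phi$~\cite{NY2,BNY}. Combining this with Theorem~\ref{thm:induced} and, for the last statement, with~\cite{KW,Jor}, we get the following.

\begin{cor}
For every $q>0$ and every $\Phi$, the dimension-preserving unitary fiber functors on $\Rep(G_q)^\Phi$ are exactly those defined by admissible pairs for a group $H$, where $H=T$ if $q\ne1$, and $H$ ranges over the closed subgroups containing $Z(G)$ with abelian identity component if $q=1$. For $G=\SU(n)$ these functors give all compact quantum groups with the fusion rules and dimensions of $\SU(n)$.
\end{cor}

\subsection{Existence of fiber functors}

Fix a set-theoretic section $s\colon G/Z\to G$ with $s(e)=e$, and let $\eps_G$ be the corresponding $Z$-valued $2$-cocycle. On $\Gamma\times G/Z$ put
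$$
\omega_G\big((a,x),(b,y),(c,z)\big)=\Phi(a,b,c)\,\langle c,\eps_G(x,y)\rangle^{-1}.
$$

\begin{thm}\label{thm:existence}
The following conditions are equivalent:
\begin{itemize}
\item[(i)] $\Rep(G)^\Phi$ is the representation category of a compact quantum group, that is, it has a unitary fiber functor;
\item[(ii)] $\Rep(G)^\Phi$ has a unitary fiber functor induced from a finite subgroup;
\item[(iii)] there are a finite subgroup $L\subset\Gamma\times G/Z$ projecting onto $\Gamma$ and a $\T$-valued $2$-cochain $\varphi$ on $L$ such that $\partial\varphi=\omega_G|_L$ and $\varphi$ is nondegenerate on $L\cap(G/Z)$.
\end{itemize}
\end{thm}

\begin{proof}
For a finite subgroup $H\supset Z$ and $S=Z$ we have $\Pi=\Gamma\times H/Z$ and $\omega=\omega_G|_\Pi$. So (ii) and (iii) are equivalent by Proposition~\ref{prop:data}. Clearly (ii) implies (i).

Assume (i). By Theorem~\ref{thm:induced} and Proposition~\ref{prop:data}, there is an admissible pair $(L,\varphi)$ for a subgroup $H$ with abelian identity component and $S=H^0Z$. We choose $\eps$ as in Section~\ref{sec:virt}, so that $\omega$ takes values in the group $\T_0$ of roots of unity. Since $\T_0$ is divisible, there is a homomorphism $r\colon\T\to\T_0$ that is the identity on $\T_0$. Then $\partial(r\circ\varphi)=\omega|_L$. The kernel of $r$ is a rational vector space, so on the finite group $E\cap L$ the cocycles $\varphi$ and $r\circ\varphi$ are cohomologous. We may therefore assume that $\varphi$ is $\T_0$-valued.

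Below $k$ is a sufficiently divisible integer. Then $k\hat S$ is a free abelian group contained in $L$, and $H_k$ is a finite subgroup containing $Z$. The group associated with $H_k$ and $S[k]$ is $\Pi_k=\Pi/k\hat S$, and its cocycle $\omega_k$ pulls back to $\omega$. Put $L_k=L/k\hat S$. We claim that inflation gives isomorphisms
\begin{equation}\label{eq:good}
\varinjlim_kH^n(L_k;\T_0)\cong H^n(L;\T_0)\qquad(n\ge0).
\end{equation}
Indeed, consider the Hochschild--Serre spectral sequences with $E_2$-terms $H^i(L_k;H^j(k\hat S;\T_0))$. The group $H^j(k\hat S;\T_0)=\Hom(\bigwedge^jk\hat S,\T_0)$ is torsion, and restriction to $kl\hat S$ kills its $l$-torsion when $j>0$. A cochain on $L_k$ takes finitely many values, so the terms with $j>0$ vanish in the direct limit. This proves~\eqref{eq:good}.

By injectivity in~\eqref{eq:good} for $n=3$, for some $k$ we have $\omega_k|_{L_k}=\partial\chi$ for a $\T_0$-valued cochain $\chi$ on $L_k$. Then $\varphi\chi^{-1}$ is a cocycle on $L$. By surjectivity for $n=2$, after increasing $k$ it is cohomologous to the pullback of a cocycle $\chi'$ on $L_k$. Now $\partial(\chi\chi')=\omega_k|_{L_k}$ and $EL_k=\Pi_k$. On $E\cap L_k\cong E\cap L$ the cocycle $\chi\chi'$ is cohomologous to $\varphi$, hence nondegenerate. So $(L_k,\chi\chi')$ is admissible for $H_k$, and (ii) holds.
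\end{proof}

\section{Products of simple groups}

\subsection{Twists of \texorpdfstring{$\SU(2)^3$}{SU(2)\^{}3}}

The simplest way to satisfy condition (iii) is to let $L$ be the graph of a homomorphism $\rho\colon\Gamma\to G/Z$. The resulting functor is an instance of graded twisting~\cite{BNY}, and it can be written down directly. Put $r(a)=s(\rho(a))$, $F(V)=V$ and
\begin{equation}\label{eq:graded}
F_2(\xi\otimes\eta)=\xi\otimes r(a)\eta\quad\text{for $\xi$ of degree $a$}.
\end{equation}
Then~\eqref{eq:fiber} holds for the cocycle $\Phi_\rho(a,b,c)=\langle c,\eps_G(\rho(a),\rho(b))\rangle$. The image of $\rho$ need not lie in a torus, and this gives counterexamples to the conjecture in \cite[Section~2.2]{NY1}.

\begin{prop}
For $G=\SU(2)^3$, all $128$ classes in $H^3(\Gamma;\T)$ are of the form $[\Phi_\rho]$. In particular, $\Rep(G)^\Phi$ has a unitary fiber functor for each of the $64$ classes that do not lift to a coboundary on $P$.
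\end{prop}

\begin{proof}
We have $\Gamma=(\Z/2\Z)^3$. Define $d_\Phi\colon\Gamma\to\Z/2\Z$ by $\Phi(a,a,a)=(-1)^{d_\Phi(a)}$; it depends only on the class of $\Phi$. The seven generators of $H^3(\Gamma;\T)\cong(\Z/2\Z)^7$ listed in \cite[Proposition~A.3]{NY1} give the functions $a_i$, $a_ia_j$ and $a_1a_2a_3$. Hence $\Phi\mapsto d_\Phi$ identifies $H^3(\Gamma;\T)$ with the group of functions vanishing at $0$, and $\alt(\Phi)\ne1$ exactly when $d_\Phi$ contains the monomial $a_1a_2a_3$.

Let the $i$-th component of $\rho$ take values in the Klein four-group in $\SO(3)$, so that it is given by two linear forms $u_i,v_i$ on $\Gamma$. Every lift to $\SU(2)$ of a nontrivial element of this group has square $-1$. Therefore
$$
d_{\Phi_\rho}=\sum_{i=1}^3a_i(u_i+v_i+u_iv_i).
$$
Taking all $v_i=0$ we get every function without the cubic term. Now take $u_1=a_2+\kappa a_1$ with $\kappa\in\Z/2\Z$, $v_1=a_3$ and $v_2=v_3=0$. The first summand is $a_1a_2a_3+\kappa a_1$ plus a combination of $a_1a_2$ and $a_1a_3$. The other two summands give an arbitrary combination of $a_2$, $a_3$, $a_1a_2$, $a_1a_3$ and $a_2a_3$. So all functions with the cubic term occur as well.
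\end{proof}

\subsection{Many factors}

When the number of factors grows, the conditions of Theorem~\ref{thm:existence} are rarely met.

\begin{prop}\label{prop:many}
Let $G_1$ be a simply connected simple compact Lie group with nontrivial center, and $G=G_1^m$. The proportion of classes in $H^3(\Gamma;\T)$ for which $\Rep(G)^\Phi$ has a unitary fiber functor tends to zero as $m\to\infty$.
\end{prop}

\begin{proof}
Let $\gamma$ generate a cyclic direct summand of order $\ell>1$ in $\widehat{Z(G_1)}$, and let $V$ be a representation of $G_1$ of degree $\gamma$ and dimension $d>0$. Denote by $\gamma_i$ and $V_i$ their copies for the $i$-th factor. The numbers $c_{ijk}=\alt(\Phi)(\gamma_i,\gamma_j,\gamma_k)$, $i<j<k$, define a homomorphism from $H^3(\Gamma;\T)$ to the group of $\binom m3$-tuples of $\ell$-th roots of unity. Evaluating it on trilinear cocycles we see that it is onto.

Given $F$, let $R_{ij}$ be the operator on $F(V_i)\otimes F(V_j)$ whose composition with the flip is $F_2^{-1}F(\sigma)F_2$, where $\sigma\colon V_i\otimes V_j\to V_j\otimes V_i$ is the flip. Transport these operators to triple products using $F_2(F_2\otimes\iota)$. By~\eqref{eq:fiber}, exchanging the first two factors corresponds to $\sigma\otimes\iota$. Exchanging the last two corresponds to $\Phi(a,b,c)\Phi(a,c,b)^{-1}\,\iota\otimes\sigma$, where $a,b,c$ are the degrees before the exchange. The braid relation for the flips then gives
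$$
R_{ij}R_{ik}R_{jk}=c_{ijk}\,R_{jk}R_{ik}R_{ij}.
$$

Regard the $n=d^4\binom m2$ entries of the matrices $R_{ij}$ as variables. Consider the entries of $R_{ij}R_{ik}R_{jk}-\zeta R_{jk}R_{ik}R_{ij}$ for all $i<j<k$ and $\zeta^\ell=1$. These are $N=\ell d^6\binom m3$ polynomials of degree at most $3$. For invertible $R_{ij}$ as above, the set of those that vanish determines $(c_{ijk})$. By \cite[Theorem~1.1]{RBG}, $N$ polynomials of degree at most $3$ in $n$ variables have at most $\binom{3N+n}{n}$ vanishing patterns. So only $e^{O(m^2\log m)}$ of the $\ell^{\binom m3}$ tuples can occur.
\end{proof}

\begin{remk}
For $q\ne1$, functors that change dimensions behave quite differently. Let $G=\SU(2)^m$, $k=2^m$ and $q+q^{-1}=k(p+p^{-1})$ for some $p>0$. Tensoring the duality vector of $\SU_p(2)$ with $\sum_ie_i\otimes e_i\in\C^k\otimes\C^k$, we get a unitary fiber functor on $\Rep(\SU_q(2))$ on which $\mathrm O(k)$ acts by automorphisms. By \cite[Proposition~A.3]{NY1}, every $\Phi$ is cohomologous to $\prod_i\eps_i(a,b)^{c_i}$ for some $2$-cocycles $\eps_i$ with values $\pm1$. Let $r$ act on the $i$-th factor by the $\eps_i$-twisted regular representation of $\Gamma$. Then precomposing the tensor structure with~\eqref{eq:graded} gives a unitary fiber functor on $\Rep(G_q)^\Phi$.
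\end{remk}

\appendix

\section{Measures on abelian groups}

We use the following consequence of Cohen's idempotent theorem \cite{Coh}, \cite[Theorem~3.1.3]{Rud}. \emph{A finite measure on a compact abelian group whose Fourier coefficients are integers is a finite sum of measures $\varphi_i\lambda_i$, where $\varphi_i$ is a trigonometric polynomial and $\lambda_i$ is the Haar probability measure of a closed subgroup.} Indeed, the Fourier transform takes finitely many values, and the indicator function of each level set is a polynomial in it, hence the transform of an idempotent measure. By Cohen's theorem this indicator is an integer combination of indicators of cosets.

\begin{prop}\label{prop:cohen}
Let $T$ be a torus, $J$ a continuous function on $T$, and $\delta\ge0$ a nonzero trigonometric polynomial with integer coefficients. Assume we are given finitely supported functions $m_\mu\colon T\to\Z$, $\mu\in\hat T$, such that for all $\mu,\nu\in\hat T$:
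\begin{itemize}
\item[(i)] $m_\mu(t)\ge0$ whenever $\delta(t)\ne0$;
\item[(ii)] $\sum_tm_\mu(t)\nu(t)=\sum_tm_\nu(t)\overline{\mu(t)}$;
\item[(iii)] $m_\nu(e)=\int_T\nu(t)J(t)\,dt$.
\end{itemize}
Then $J$ is constant.
\end{prop}

\begin{proof}
Let $\Lambda\subset T$ be the countable subgroup generated by the supports of the functions $m_\nu$. Give it the discrete topology, and let $Y$ be its compact dual. The restriction map $\hat T\to Y$ has dense image, since the characters of $T$ separate the points of $\Lambda$. We denote the image of $\mu$ again by $\mu$.

\smallskip\noindent
\emph{Step 1. A measure with integer Fourier coefficients.}
Write $\delta=\sum_\beta\delta_\beta\beta$ with $\beta\in\hat T$ and $\delta_\beta\in\Z$. For $y\in Y$, define a linear functional $\rho_y$ on the trigonometric polynomials on $T$ by
$$
\rho_y(\nu)=\sum_\beta\delta_\beta\sum_{t\in\Lambda}m_{\beta+\nu}(t)\overline{y(t)}\qquad(\nu\in\hat T).
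$$
For fixed $\nu$ this is a continuous function of $y$. By (ii), $\rho_\mu$ is integration against the finitely supported measure with masses $\delta(t)m_\mu(t)$, which is positive by (i). Its total mass $\rho_\mu(1)$ is bounded in $\mu$. By density, every $\rho_y$ is a positive measure, and $y\mapsto\rho_y$ is weakly$^*$ continuous.

Define a finite positive measure $\rho$ on $T\times Y$ by
$$
\int f(t)h(y)\,d\rho=\int_Y\rho_y(f)h(y)\,dy .
$$
Its marginal on $Y$ is absolutely continuous. For $\nu\in\hat T$ and $t_0\in\Lambda$ we have
$$
\int\nu(t)y(t_0)\,d\rho=\sum_\beta\delta_\beta\,m_{\beta+\nu}(t_0)\in\Z .
$$
Taking $t_0=e$ and using (iii), we see that the marginal of $\rho$ on $T$ is $\delta J\,dt$.

\smallskip\noindent
\emph{Step 2. The subgroups carrying $\rho$.}
By Cohen's theorem, $\rho=\sum_i\varphi_i\lambda_i$, where $\lambda_i$ is the Haar measure of a closed subgroup $H_i\subset T\times Y$. The Haar measures of two commensurable subgroups are multiples, by trigonometric polynomials, of the Haar measure of their product. So we may assume that the $H_i$ are pairwise incommensurable and all summands are nonzero. The summands are then mutually singular, whence $0\le\varphi_i\lambda_i\le\rho$. Both marginals of $\rho$ are absolutely continuous, so both projections of $H_i$ have positive measure. Thus $H_i$ projects onto $T$ and onto an open subgroup $Y_i\subset Y$.

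Put $D_i=H_i\cap T$. For $y\in Y_i$ the set $\{t\mid(t,y)\in H_i\}$ is a coset of $D_i$. Let $\rho^i_y$ be the invariant probability measure on this coset multiplied by $[Y:Y_i]\varphi_i(\cdot,y)$, and put $\rho_y^i=0$ for $y\notin Y_i$. These measures are positive, depend continuously on $y$, and disintegrate $\varphi_i\lambda_i$. By continuity,
\begin{equation}\label{eq:fibers}
\rho_y=\sum_i\rho_y^i\quad\text{for all }y\in Y .
\end{equation}
The set of $y$ with $\rho_y^i\ne0$ is open and nonempty, so it contains some $\mu\in\hat T$. As $\rho^i_\mu\le\rho_\mu$ is finitely supported, $D_i$ is finite.

It follows that $H_i\cap H_j$ has infinite index in $H_i$ for $j\ne i$. Otherwise its projection to $Y$ would be open, and since $D_j$ is finite, it would have finite index in $H_j$ too. In particular, $H_i\cap H_j$ is nowhere dense in $H_i$.

\smallskip\noindent
\emph{Step 3. Integrality.}
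The set $U_i=\{(t,y)\in H_i\mid\delta(t)\ne0\}$ is open and has full measure in $H_i$. On it consider the continuous function
$$
k_i(t,y)=\frac{[Y:Y_i]}{|D_i|}\,\frac{\varphi_i(t,y)}{\delta(t)} .
$$
Suppose $(t,\mu)\in U_i$, with $\mu\in\hat T$, lies in no other $H_j$. Comparing the masses at $t$ in~\eqref{eq:fibers}, we get $k_i(t,\mu)=m_\mu(t)\in\Z$. Such points are dense in $U_i$, because the projection $H_i\to Y$ is open. Hence $k_i$ is integer-valued, and so it is locally constant.

A trigonometric polynomial that vanishes on a nonempty open subset of a compact connected abelian group vanishes identically, since it factors through a torus. Applying this to linear combinations of $\varphi_i$ and $\delta$ on the cosets of the identity component $H_i^0$, we conclude that $k_i$ is constant on the intersection of $U_i$ with each such coset. Therefore the measure $\delta^{-1}\varphi_i\lambda_i$ is invariant under $H_i^0$. This group projects onto $T$, so the marginal of $\delta^{-1}\varphi_i\lambda_i$ on $T$ is translation invariant. These marginals add up to $J\,dt$, and hence $J$ is constant.
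\end{proof}

\begin{thebibliography}{BDRV}

\bibitem[BDRV]{BDRV} J.~Bichon, A.~De Rijdt and S.~Vaes, \emph{Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups}, Comm. Math. Phys. \textbf{262} (2006), 703--728.

\bibitem[BNY]{BNY} J.~Bichon, S.~Neshveyev and M.~Yamashita, \emph{Graded twisting of categories and quantum groups by group actions}, Ann. Inst. Fourier \textbf{66} (2016), arXiv:1506.09194.

\bibitem[Coh]{Coh} P.~J.~Cohen, \emph{On a conjecture of Littlewood and idempotent measures}, Amer. J. Math. \textbf{82} (1960), 191--212.

\bibitem[EG]{EG} P.~Etingof and S.~Gelaki, \emph{On cotriangular Hopf algebras}, Amer. J. Math. \textbf{123} (2001), 699--713.

\bibitem[Gel]{Gel} S.~Gelaki, \emph{Hopf $2$-cocycles for certain affine algebraic reductive groups}, preprint (2026), arXiv:2607.18599.

\bibitem[HLS]{HLS} R.~H{\o}egh-Krohn, M.~B.~Landstad and E.~St{\o}rmer, \emph{Compact ergodic groups of automorphisms}, Ann. of Math. (2) \textbf{114} (1981), 75--86.

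\bibitem[Jor]{Jor} B.~P.~A.~Jordans, \emph{A classification of $SU(d)$-type C$^*$-tensor categories}, Internat. J. Math. \textbf{25} (2014).

\bibitem[KW]{KW} D.~Kazhdan and H.~Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math., vol.~16, Part~2, Amer. Math. Soc., 1993, 111--136.

\bibitem[La]{La} M.~B.~Landstad, \emph{Ergodic actions of nonabelian compact groups}, in: Ideas and methods in mathematical analysis, stochastics, and applications, Cambridge Univ. Press, 1992, 365--388.

\bibitem[Mov]{Mov} M.~V.~Movshev, \emph{Twisting in group algebras of finite groups}, Funct. Anal. Appl. \textbf{27} (1993), 240--244.

\bibitem[NT]{NT} S.~Neshveyev and L.~Tuset, \emph{On second cohomology of duals of compact groups}, Internat. J. Math. \textbf{22} (2011), arXiv:1011.4569.

\bibitem[NY1]{NY1} S.~Neshveyev and M.~Yamashita, \emph{Twisting the $q$-deformations of compact semisimple Lie groups}, J. Math. Soc. Japan \textbf{67} (2015), arXiv:1305.6949.

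\bibitem[NY2]{NY2} S.~Neshveyev and M.~Yamashita, \emph{Classification of non-Kac compact quantum groups of $\SU(n)$ type}, Int. Math. Res. Not. (2016), arXiv:1405.6574.

\bibitem[NY3]{NY3} S.~Neshveyev and M.~Yamashita, \emph{Towards a classification of compact quantum groups of Lie type}, in: Operator algebras and applications, The Abel Symposium 2015, Springer, arXiv:1603.05519.

\bibitem[Ost]{Ost} V.~Ostrik, \emph{Module categories over the Drinfeld double of a finite group}, Int. Math. Res. Not. (2003), 1507--1520.

\bibitem[RBG]{RBG} L.~R\'onyai, L.~Babai and M.~K.~Ganapathy, \emph{On the number of zero-patterns of a sequence of polynomials}, J. Amer. Math. Soc. \textbf{14} (2001), 717--735.

\bibitem[Rud]{Rud} W.~Rudin, \emph{Fourier analysis on groups}, Interscience, 1962.

\bibitem[Tam]{Tam} D.~Tambara, \emph{Invariants and semi-direct products for finite group actions on tensor categories}, J. Math. Soc. Japan \textbf{53} (2001), 429--456.

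\bibitem[Wa1]{Wa1} A.~Wassermann, \emph{Ergodic actions of compact groups on operator algebras. II. Classification of full multiplicity ergodic actions}, Canad. J. Math. \textbf{40} (1988), 1482--1527.

\bibitem[Wa2]{Wa2} A.~Wassermann, \emph{Coactions and Yang--Baxter equations for ergodic actions and subfactors}, in: Operator algebras and applications, Vol.~2, London Math. Soc. Lecture Note Ser., vol.~136, 1988, 203--236.

\bibitem[Wor]{Wor} S.~L.~Woronowicz, \emph{Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups}, Invent. Math. \textbf{93} (1988), 35--76.

\end{thebibliography}

\end{document}
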